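\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rmax}{\widetilde{\max}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Gromov width of coadjoint orbits of real groups]{Gromov width of
coadjoint orbits of real semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the Gromov width of every regular semisimple
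coadjoint orbit of a real semisimple Lie group: it is $2\pi$ times the
least pairing of the orbit with a compact simple imaginary coroot, and it
is infinite if there is no such coroot. We also decide, for every
semisimple orbit, whether the width is finite. As an application, a
discrete series representation has a Whittaker model exactly when its
orbit contains symplectic balls of every size.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
The {\it Gromov width} $w(Y,\omega)$ of a symplectic manifold of dimension
$2n$ is the supremum of the numbers $a$ for which the ball
$\{z\in\C^n:\pi|z|^2\le a\}$ embeds symplectically in $Y$. Gromov's
non-squeezing theorem \cite{Gr} showed that this invariant is not governed
by volume. A basic problem is to compute it for the homogeneous symplectic
manifolds of a semisimple group $G$, that is, for the coadjoint orbits.

For compact $G$ this problem has a long history. Karshon and Tolman
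\cite{KT} and Lu \cite{Lu} treated Grassmannians. The conjectured general
answer, for the orbit of $\lambda$, is $2\pi$ times the least nonzero value
of $|\lambda(H_\alpha)|$ over the coroots $H_\alpha$. Caviedes Castro
\cite{Ca} proved the upper bound. The lower bound is due to Fang,
Littelmann and Pabiniak \cite{FLP} for $\lambda$ on a rational line, and to
Alekseev, Hoffman, Lane and Li \cite{AHLL} for regular $\lambda$.

For noncompact $G$, the width can be read off in the few cases where the
orbit has been identified with a standard manifold. Hermitian symmetric
spaces of noncompact type are symplectic vector spaces (McDuff \cite{Mc}).
More generally, the orbits of the holomorphic discrete series are products
of a compact orbit and a vector space (Deltour \cite{De}). Hyperbolic
orbits are cotangent bundles \cite{ABB}, and $SO(4,1)/U(2)$ is the resolved
conifold (Fine and Panov \cite{FP}). For the remaining orbits we know of no
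formula in the literature, even a conjectural one.\medskip

In this paper we solve the problem for the regular semisimple orbits of all
real semisimple groups. The answer is not the width of the orbit of a
maximal compact subgroup. For instance, every regular elliptic orbit of
$SU(2,1)$ retracts onto a symplectic sphere, but for two of the three Weyl
chambers the width is the area of this sphere, and for the third it is
infinite.

\subsection{Results}
Our results are as follows.

\begin{itemize}
\item The width of the orbit of a regular semisimple $\lambda$ is
$2\pi\min|\lambda(H_\alpha)|$, where $\alpha$ runs over those simple roots
of the imaginary root system that are compact (Theorem \ref{T1}). No
rationality assumption is made on $\lambda$.

\item An arbitrary semisimple orbit has infinite width if and only if the
moment map of a certain conormal bundle is generically finite (also
Theorem \ref{T1}). When the orbit is singular and the width is finite, we
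bound it from below but do not compute it.

\item The orbit of a discrete series representation has infinite width if
and only if the representation has a Whittaker model (Corollary
\ref{Cwhit}).
\end{itemize}\medskip

The proof starts by making an elliptic orbit into a K\"ahler manifold, as
the fixed locus of an involution of a hyperk\"ahler complex orbit. This
device goes back to Vergne \cite{Ve}; see also \cite[\S3]{Bie}. We
identify the K\"ahler manifold with a conormal bundle and control the
growth of its potential. Balls are then produced by gluing in functions
with logarithmic poles, as in \cite{MP,WN}, and they are obstructed by
rational curves, as in \cite{Gr,BC}. The two bounds meet because a regular
nilpotent element lies in only one Borel subalgebra. Parabolic induction
reduces the general case to the elliptic one.

\section{The Gromov width}\label{S2}

We begin with notation. Let $\mf g=\mf k\oplus\mf p$ be a real semisimple
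Lie algebra with Cartan involution $\theta$, and put
$\mf u=\mf k\oplus i\mf p$. Let $G_\C$ be the adjoint group of $\mf g_\C$,
and let $G,K,U,K_\C$ be its connected subgroups with Lie algebras
$\mf g,\mf k,\mf u,\mf k_\C$. Fix a $G$-invariant and $\theta$-invariant
symmetric form $\ip{\ }{\ }$ that is positive on $\mf k$ and negative on
$\mf p$. Its bilinear extension is positive on $\mf u$. We use it to
identify $X\in\mf g$ with $\lambda=\ip{X}{\cdot}\in\mf g^*$. The orbit
$\OO_X=G\cdot X$ carries the Kirillov--Kostant--Souriau form
\[ \omega([\xi,X],[\eta,X])=\ip{X}{[\xi,\eta]}. \]
Moment maps are normalized so that the inclusion of an orbit is one. We put
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, so the standard form on $\C^n$
is $dd^c(\pi|z|^2)$, and the Fubini--Study form
$\omega_{FS}=dd^c\log|v|^2$ gives a line area $1$. A point has infinite
width, and $\min\emptyset=\infty$.

A semisimple $X$ is conjugate to an element $\tau+\gamma$ with
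$\tau\in\mf k$, $\gamma\in\mf p$ and $[\tau,\gamma]=0$, and we always take
it in this form. The orbit is {\it elliptic} if $\gamma=0$. If $X$ is
regular, its centralizer $\mf h$ is a $\theta$-stable Cartan subalgebra. A
root $\alpha$ of $\mf h_\C$ is {\it imaginary} if it vanishes on
$\mf h\cap\mf p$. Its root space then lies in $\mf k_\C$ or in $\mf p_\C$,
and $\alpha$ is called {\it compact} or {\it noncompact} accordingly. The
imaginary roots form a root system, in which those with $i\alpha(X)>0$ form
a positive system. Let $\Pi_c$ be the set of its simple roots that are
compact. Our main result is the following

\begin{theorem}\label{T1}
Let $X=\tau+\gamma\in\mf g$ be semisimple, and $\lambda=\ip{X}{\cdot}$.
\begin{enumerate}
\item If $X$ is regular, then
\[ w(\OO_X)=2\pi\min_{\alpha\in\Pi_c}|\lambda(H_\alpha)|. \]

\item In general, let $\mf m$ be the centralizer of $\gamma$ in $\mf g$.
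Let $\mf n\subset\mf m_\C$ be the sum of the eigenspaces of $\ad\tau$ with
eigenvalues in $-i\R_{>0}$, and let $K_0\subset K_\C$ be the connected
subgroup with Lie algebra $(\mf k\cap\mf m)_\C$. Then $w(\OO_X)=\infty$ if
and only if
\[ \dim K_0\cdot(\mf n\cap\mf p_\C)=\dim\mf n. \]
In every case $w(\OO_X)\ge2\pi\min|\lambda(H_\alpha)|$, where $\alpha$ runs
over the roots in $\mf n$ of a Cartan subalgebra of $\mf m_\C$ containing
$\tau$.
\end{enumerate}
\end{theorem}

\noindent The proof occupies this section and the next. Until
\S\ref{Sind} we consider only elliptic orbits, so $X=\tau\in\mf k$.

\subsection{An involution and a K\"ahler structure}

Let $\mf n\subset\mf g_\C$ be as in the theorem, and let $Q\subset G_\C$ be
the parabolic subgroup whose Lie algebra has nilradical $\mf n$. Then
$U\cdot\tau=G_\C/Q$, and the Kirillov--Kostant--Souriau form of this orbit
is K\"ahler. It contains the complex submanifold
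$Z:=K\cdot\tau=K_\C/(K_\C\cap Q)$, whose form we denote by $\omega_Z$. Put
\[ E:=\{(k\tau,ky): k\in K,\ y\in\mf n\cap\mf p_\C\}\subset
Z\times\mf p_\C, \]
and let $b:E\to Z$ and $x:E\to\mf p_\C$ be the projections. Thus $E$ is the
conormal bundle of $Z$ in $G_\C/Q$, it has complex dimension $\dim\mf n$,
and $x$ is proper.

We need the following facts about complex orbits.

\begin{theorem}[Kronheimer \cite{Kr}, Biquard \cite{Biq}, Kovalev
\cite{Kov}]\label{Thk}
For $\tau\in\mf u$ there is a hyperk\"ahler manifold $\mathcal M$, with
complex structures $I_j$ and K\"ahler forms $\omega_j$ $(j=1,2,3)$, and an
action of $U$ with moment maps $\mu_j:\mathcal M\to\mf u$, such that:
\begin{enumerate}
\item[(a)] $\nu:=\mu_1-i\mu_3$ is a diffeomorphism onto $G_\C\cdot\tau$,
and it pulls the holomorphic Kirillov--Kostant--Souriau form back to
$\omega_1-i\omega_3$;

\item[(b)] each automorphism $\sigma$ of $\mf u$ fixing $\tau$ acts on
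$\mathcal M$, preserving the hyperk\"ahler structure, and
$\mu_j\circ\sigma=\sigma\circ\mu_j$;

\item[(c)] there is a circle action $R_t$, commuting with $U$ and with
these automorphisms, which preserves $I_1,\omega_1,\mu_1$ and multiplies
the $I_1$-holomorphic map $\mu_2+i\mu_3$ by $e^{it}$.
\end{enumerate}
\end{theorem}

\noindent Here $\mathcal M$ is the moduli space of solutions
$(T_0,T_1,T_2,T_3)$ of Nahm's equations on a half-line with limit
$(0,\tau,0,0)$, and the $\mu_j$ are the boundary values of the $T_j$, up to
sign conventions. Part (a) is the main result of the cited papers, for this
limit. The actions in (b) and (c) apply $\sigma$ to a solution and rotate
$(T_2,T_3)$; both preserve the equations and the boundary conditions. See
\cite[\S2]{Bie} for an exposition.

\begin{prop}\label{Pmodel}
There is a diffeomorphism $\OO_\tau\cong E$, restricting to the identity on
$Z$, under which $\omega$ becomes a K\"ahler form invariant under
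multiplication by $e^{it}$ in the fibers. It is equivariant for $K$, and
for all automorphisms of $\mf g$ that commute with $\theta$ and fix $\tau$.
\end{prop}

\begin{proof}\hfill
\begin{enumerate}
\item The map $\theta\circ R_\pi$ is an $I_1$-holomorphic involution of
$\mathcal M$ preserving $\omega_1$. Under $\nu$ it becomes complex
conjugation with respect to $\mf g$. Its fixed locus is therefore
$G_\C\tau\cap\mf g$, whose components are $G$-orbits. Let $Y$ be the
component with $\nu(Y)=\OO_\tau$. It is an $I_1$-complex submanifold, and
$\omega_1|_Y=\nu^*\omega$ by (a). It is stable under the circle, under $K$,
and under the automorphisms in the statement. On $Y$ we have
$\mu_1\in\mf k$ and $\mu_2,\mu_3\in i\mf p$. Hence $x:=\mu_2+i\mu_3$ is a
holomorphic map $Y\to\mf p_\C$.

\item On $Y$ we have $|\mu_1|^2-|\mu_3|^2=\ip{\nu}{\nu}=|\tau|^2$. Applying
$R_{\pi/2}$ gives the same identity for $\mu_2$. Thus
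\begin{equation}\label{Enorm}
|x|^2=2|\mu_3|^2=2(|\mu_1|^2-|\tau|^2).
\end{equation}
Since $\OO_\tau$ is closed, $x$ is proper. Moreover
$x^{-1}(0)=\OO_\tau\cap\mf k=Z$: if $\xi\in\mf p$ and
$e^{\ad\xi}\tau\in\mf k$, then $\sinh(\ad\xi)\tau=0$, so $[\xi,\tau]=0$.
The circle does not change $\nu$ on $Z$, and it rotates $x$. So $Z$ is
exactly its fixed locus, and is a complex submanifold.

\item Since $x$ is proper and equivariant, the circle action extends to a
holomorphic action of $\C^\times$, and $t\cdot y$ approaches $Z$ as
$t\to0$. Along $Z$ the kernel of $d\mu_3$ is $TZ$, because $-i\mu_3$ is the
projection $\OO_\tau\to\mf p$. Hence $dx$ is injective on the normal bundle
$N$ of $Z$, and the circle acts on $N$ with weight $1$. Linearizing the
circle action at the points of $Z$, we see that
$b(y):=\lim_{t\to0}t\cdot y$ exists and defines a holomorphic submersion
$Y\to Z$.

The map $(b,x):Y\to Z\times\mf p_\C$ is proper and $\C^\times$-equivariant,
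and it is an embedding near $Z$. So it is a closed embedding. The image of
$b^{-1}(\tau)$ is a smooth cone in $\mf p_\C$, hence is the linear subspace
$dx(N_\tau)$.

\item It remains to identify the complex structures. Let $\mf l$ be the
centralizer of $\tau$ in $\mf g$. Then $T_\tau Y=\mf l^\perp$ is the
$\omega$-orthogonal sum of $T_\tau Z=\mf k\cap\mf l^\perp$ and
$N_\tau=\mf p\cap\mf l^\perp$, and $\omega(\xi,\eta)=\ip{[\tau,\xi]}{\eta}$.
The operator $\ad\tau$ is complex linear and skew-Hermitian on each
summand. If $[\tau,\xi]=aI_1\xi$ with $\xi\ne0$, then
\[ 0<\omega(\xi,I_1\xi)=a\ip{I_1\xi}{I_1\xi}. \]
So $a>0$ on $T_\tau Z$ and $a<0$ on $N_\tau$. The first inequality says
that $Z=K_\C/(K_\C\cap Q)$ as a complex manifold. The second gives
$dx(N_\tau)\subset\mf n\cap\mf p_\C$, and the dimensions agree. By
$K$-equivariance, $(b,x)$ maps $Y$ onto $E$.
\end{enumerate}
\end{proof}

\subsection{Growth of the potential}

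From now on we identify $\OO_\tau$ with $E$.

\begin{prop}\label{Ppot}
We have $\omega=b^*\omega_Z+dd^c\varphi$, where $\varphi\ge0$ is a smooth
function that vanishes on $Z$, is invariant under the symmetries in
Proposition \ref{Pmodel}, and satisfies $\varphi/\log|x|\to\infty$ as
$|x|\to\infty$.
\end{prop}

\begin{proof}
Since $E$ is simply connected, the circle action has a Hamiltonian $\rho$.
We take it to vanish on $Z$, with the sign and scale that would give
$\pi|z|^2$ on $\C$. Its gradient is a positive multiple of the Euler field
of the fibers, so $\rho\ge0$. If $m_r$ denotes multiplication by $r>0$,
Cartan's formula gives
$r\frac{d}{dr}m_r^*\omega=2\,dd^c(\rho\circ m_r)$. Therefore
\[ \varphi(y):=2\int_0^1\rho(ry)\,\frac{dr}{r} \]
is smooth and satisfies $dd^c\varphi=\omega-b^*\omega_Z$. As
$r\frac{d}{dr}\varphi(ry)=2\rho(ry)$, the growth statement follows once we
know that $\rho$ is proper.

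Let $\xi\in\mf k$ with $|\xi|\le1$. The gradient of $\ip{\mu_1}{\xi}$ is
$x$-related to the linear vector field $\pm i\ad\xi$ on $\mf p_\C$. So for
a large constant $C$, independent of $\xi$, the gradient of
$f=C\rho+\ip{\mu_1}{\xi}$ is $x$-related to the linear vector field of a
positive definite Hermitian operator. Since $x$ is proper, the downward
gradient flow of $f$ exists for all positive times and approaches $Z$.
Hence $f\ge\min_Zf\ge-|\tau|$. This holds for all $\xi$, so
$|\mu_1|\le|\tau|+C\rho$. By \eqref{Enorm}, $\rho$ is proper.
\end{proof}

\subsection{Two bounds for K\"ahler manifolds}

We write $\rmax$ for a regularized maximum \cite[Lemma I.5.18]{Dem} that
agrees with $\max$ when its two arguments differ by at least $1$. It
preserves smoothness, as well as the conditions $\eta+dd^cu\ge0$ and
$\eta+dd^cu>0$ for a closed real $(1,1)$-form $\eta$. The first lemma is a
noncompact version of the usual passage from Seshadri constants to balls
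\cite{MP,WN}.

\begin{lemma}\label{Llow}
Let $(Y,\omega)$ be a K\"ahler manifold, and let $u:Y\to[-\infty,\infty)$
be continuous, and smooth where it is finite. Suppose that:
\begin{enumerate}
\item $\omega+dd^cu\ge0$ where $u$ is finite;
\item the sets $\{u\ge-C\}$ are compact;
\item $u=a\log|z|^2+O(1)$ in holomorphic coordinates $z$ centered at some
point, where $a>0$.
\end{enumerate}
Then $w(Y,\omega)\ge a$.
\end{lemma}

\begin{proof}
Fix $0<a_1<a_2<a_3<a$, and replace $u$ by $(a_3/a)u$. Then
$\omega+dd^cu>0$, and the pole has coefficient $a_3$. After rescaling $z$,
we may assume that (3) holds near the ball $B=\{|z|\le1\}$, and that
$\omega=dd^ch$ there. Let $A$ be the shell $\{1/2\le|z|\le1\}$.

Choose a smooth strictly plurisubharmonic function $f$ on $\C^n$ that
equals $\pi|z|^2$ for $\pi|z|^2\le a_1$, and equals $a_2\log|z|^2+O(1)$ at
infinity. Such an $f$ exists: as a function of $s=\log|z|^2$, it need only
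continue the convex function $\pi e^s$ with slope increasing from $a_1$ to
$a_2$. For $R\ge1$ put
\[ f_R(z)=f(Rz)-a_2\log R^2-C. \]
We can fix $C$, independent of $R$, so that $f_R<h+u-1$ on $A$. On the ball
$B_R=\{\pi|Rz|^2\le a_1\}$ we have
\[ f_R-h-u\ge(a_3-a_2)\log R^2-O(1), \]
which exceeds $1$ for large $R$. Fix such an $R$, and choose $C'$ with
$u>1-C'$ on $A$. Define
\[ \tilde u=\begin{cases}\rmax(h+u,f_R)-h&\text{on }B,\\
\rmax(u,-C')&\text{outside }\{|z|<1/2\}.\end{cases} \]
Both expressions equal $u$ on $A$. So $\tilde u$ is smooth, it is constant
outside a compact set, and $\omega+dd^c\tilde u$ is K\"ahler. On $B_R$ this
form is $dd^c(\pi|Rz|^2)$, which makes $B_R$ a standard ball of size $a_1$.
Moser's argument applies to the compactly supported path
$\omega+t\,dd^c\tilde u$, and gives $w(Y,\omega)\ge a_1$.
\end{proof}

For upper bounds we use the following result, which combines Gromov's
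argument with the nonvanishing of Gromov--Witten invariants due to Koll\'ar
and Ruan. {\it If a projective manifold with a K\"ahler form has a covering
family of rational curves of area $a$, then its Gromov width is at most
$a$.} This is \cite[Theorem 1.1]{BC}, which is stated for minimal families
of rational curves; a covering family of least area is minimal (compare
\cite[IV.2.4]{Kol}).

\begin{lemma}\label{Lup}
Let $P$ be a projective manifold with a K\"ahler form $\omega_P$, and let
$Y\subset\C^m\times P$ be a smooth irreducible closed subvariety with a
K\"ahler form $\omega=\omega_P+dd^c\varphi$. Suppose that a dense open
subset of $Y$ is covered by an irreducible algebraic family of complete
rational curves of area $a$. Then $w(Y,\omega)\le a$.
\end{lemma}

\begin{proof}
Let $x$ be the projection to $\C^m$. A closed ball of size $c$ embedded in
$Y$ lies in some set $\{|x|<r\}$. Since $\varphi$ is bounded on
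$\{|x|\le3r\}$, there are constants $A>0$ and $B$ such that
$\chi=A\log(1+|x|^2)-B$ satisfies
\[ \chi<\varphi-1\ \text{ for }|x|\le r,\qquad
\chi>\varphi+1\ \text{ for }2r\le|x|\le3r. \]
Let $\tilde\varphi$ be $\rmax(\varphi,\chi)$ for $|x|\le3r$, and $\chi$
elsewhere. The form $\tilde\omega=\omega_P+dd^c\tilde\varphi$ is
semipositive. It equals $\omega$ for $|x|\le r$, and equals
$\omega_P+A\omega_{FS}$ for $|x|\ge2r$. So it extends smoothly to a
projective resolution $\overline Y$ of the closure of $Y$ in
$\PP^m\times P$, chosen to be an isomorphism over $Y$.

Let $\eta$ be a K\"ahler form on $\overline Y$, and let $c'<c$. For small
$\epsilon>0$, Moser's argument on the ball shows that the K\"ahler manifold
$(\overline Y,\tilde\omega+\epsilon\eta)$ contains a ball of size $c'$. Our
curves have area $a+\epsilon a'$ for this form, where $a'$ is their
$\eta$-area. Hence $c'\le a+\epsilon a'$. Now let $\epsilon\to0$ and
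$c'\to c$.
\end{proof}

\noindent By Proposition \ref{Ppot}, the hypothesis on $\omega$ holds for
$E\subset\mf p_\C\times Z$.

\subsection{Regular elliptic orbits}

Choose a maximal abelian subalgebra of $\mf u$ containing $\tau$, and a set
$\Pi$ of simple roots for which $Q$ is standard. Let $\Pi_\tau$ consist of
the $\alpha\in\Pi$ with $\alpha(\tau)\ne0$. For $S\subset\Pi_\tau$, let
$Q_S\supset Q$ be the standard parabolic subgroup whose Levi factor has
simple roots $\Pi\setminus S$. Consider the map
\[ \Phi_S:E\to G_\C/Q_S\times\mf p_\C \]
whose components are the projection of $b$, and $x$.

\begin{prop}\label{Plow}
If $\Phi_S$ is generically finite onto its image, then
$w(\OO_\tau)\ge2\pi\min_{\alpha\in S}|\lambda(H_\alpha)|$.
\end{prop}

\begin{proof}
Let $a>0$ be any real number not exceeding the right side. For
$\alpha\in\Pi_\tau$, let $\omega_\alpha$ be the pullback to $G_\C/Q$ of
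$\omega_{FS}$ under the map to the projectivized fundamental representation
attached to $\alpha$. It is $U$-invariant and semipositive. The
Kirillov--Kostant--Souriau form of $U\cdot\tau$ is
$2\pi\sum_{\alpha\in\Pi_\tau}|\lambda(H_\alpha)|\,\omega_\alpha$. The form
$\omega_S=\sum_{\alpha\in S}\omega_\alpha$ is the pullback of $\omega_{FS}$
under an embedding $G_\C/Q_S\subset\PP(V)$, with $V$ a unitary
representation. Thus $\omega_Z\ge a\,\omega_S$ on $Z$.

Write $\Phi_S=([v],x)$, and choose a point $y_0\in E$ at which $\Phi_S$ is
an immersion. Let $\Phi_S(y_0)=([v_0],x_0)$, and let $v'$ be the component
of $v$ orthogonal to $v_0$. Define
\[ \psi=\log\Big(\frac{|v'|^2}{|v|^2}+|x-x_0|^2\Big),\qquad
u=a\psi-\varphi. \]
For a local holomorphic lift $v$, the function
$\psi+\log|v|^2=\log(|v'|^2+|v|^2|x-x_0|^2)$ is the logarithm of a sum of
squared moduli of holomorphic functions. Hence
\[ \omega+dd^cu=b^*\omega_Z+a\,dd^c\psi\ge a(b^*\omega_S+dd^c\psi)\ge0. \]
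Since $\psi=O(\log|x|)$ at infinity, Proposition \ref{Ppot} shows that
$u\to-\infty$ there. Finally, $u=a\log|z|^2+O(1)$ near $y_0$, because
$\Phi_S$ is an immersion at $y_0$. Now apply Lemma \ref{Llow}.
\end{proof}

\begin{prop}\label{Preg}
Suppose that the centralizer of $\tau$ in $\mf g$ is a Cartan subalgebra
contained in $\mf k$. Then:
\begin{enumerate}
\item $\Phi_S$ is generically finite for $S=\Pi_c$;
\item for each $\alpha\in\Pi_c$, the variety $E$ is covered by a family of
complete rational curves of area $2\pi|\lambda(H_\alpha)|$.
\end{enumerate}
Consequently $w(\OO_\tau)=2\pi\min_{\alpha\in\Pi_c}|\lambda(H_\alpha)|$.
\end{prop}

\begin{proof}
Here $Q$ is a Borel subgroup and all roots are imaginary.
\begin{enumerate}
\item Let $e$ be the sum of nonzero root vectors for the noncompact simple
roots. Then $e\in\mf n\cap\mf p_\C$, so $(\tau,e)\in E$. A point of $E$
with the same image under $\Phi_S$ is given by a Borel subgroup of $Q_S$
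whose Lie algebra contains $e$. The simple roots of the Levi quotient of
$Q_S$ are exactly the noncompact simple roots, so $e$ projects to a regular
nilpotent element of this quotient. Such an element lies in a unique Borel
subalgebra. Thus one fiber of $\Phi_S$ is a single point, and $\Phi_S$ is
generically finite because $E$ is irreducible.

\item Let $L_\alpha$ be the subgroup generated by the root subgroups for
$\pm\alpha$. Since $\alpha$ is compact, $L_\alpha\subset K_\C$. Since
$\alpha$ is simple, $L_\alpha$ preserves the sum $\mf n_\alpha$ of the
positive root spaces other than that of $\alpha$. Hence it preserves
$\mf n\cap\mf p_\C=\mf n_\alpha\cap\mf p_\C$. Let $C_\alpha\cong\PP^1$ be
the orbit of $\tau\in Z$ under $L_\alpha$. It follows that
$C_\alpha\times\{y\}\subset E$ for every $y\in\mf n\cap\mf p_\C$. These
curves and their $K_\C$-translates cover $E$, and their area is
$\int_{C_\alpha}\omega_Z=2\pi|\lambda(H_\alpha)|$.
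\end{enumerate}
The formula follows from Proposition \ref{Plow} and Lemma \ref{Lup}.
\end{proof}

\section{Singular orbits and parabolic induction}

\subsection{Singular elliptic orbits}

We return to an arbitrary $\tau\in\mf k$. If $x:E\to\mf p_\C$ is
generically finite, then $w(\OO_\tau)=\infty$ by Proposition \ref{Plow}
with $S=\emptyset$. For the converse we have the following

\begin{prop}\label{Psing}
If $x$ is not generically finite, then a dense open subset of $E$ is
covered by a family of complete rational curves. In particular,
$w(\OO_\tau)<\infty$.
\end{prop}

\begin{proof}
The image $x(E)=K_\C\cdot(\mf n\cap\mf p_\C)$ is irreducible and consists
of nilpotent elements. By Kostant and Rallis \cite{KR}, there are finitely
many nilpotent $K_\C$-orbits in $\mf p_\C$, and
$\dim G_\C e=2\dim K_\C e$ for each $e\in\mf p_\C$. So $x(E)$ has a dense
orbit $K_\C e$. Let $F$ be a component of $x^{-1}(e)$. By equivariance, $F$
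is a smooth projective variety of dimension $d=\dim E-\dim K_\C e>0$, and
$K_\C\cdot F$ is dense in $E$. It suffices to show that $F$ is uniruled.
\begin{enumerate}
\item Let $m:T^*(G_\C/Q)\to\mf g_\C$ be the moment map. It is generically
finite onto its image, and restricts to $x$ on the Lagrangian subvariety
$E$. Complete $e$ to an $\mf{sl}_2$-triple $(e,h,e^-)$, and let
$\Sigma=e+\ker\ad e^-$ be the Slodowy slice. The action map
$G_\C\times\Sigma\to\mf g_\C$ is smooth, hence so is
$G_\C\times m^{-1}(\Sigma)\to T^*(G_\C/Q)$. Thus the component
$\widetilde\Sigma$ of $m^{-1}(\Sigma)$ containing $F$ is smooth, of
dimension $2\dim E-\dim G_\C e=2d$. Also $G_\C\cdot\widetilde\Sigma$ is
open, so $m$ is generically finite on $\widetilde\Sigma$.

\item At a point $y\in F$, the symplectic orthogonal of
$T_y\widetilde\Sigma$ consists of the vectors $\xi\cdot y$ with
$\xi\in[e^-,\mf g_\C]$. On it the symplectic form is
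$\pm\ip{e}{[\xi,\xi']}$, which is nondegenerate because
$\mf g_\C=\ker\ad e\oplus[e^-,\mf g_\C]$. So $\widetilde\Sigma$ is
symplectic along $F$. Since $F\subset E$ is isotropic of dimension $d$, its
conormal bundle in $\widetilde\Sigma$ is isomorphic to $T_F$.

\item Let $D$ be the exceptional divisor of the blow-up of
$\widetilde\Sigma$ along $F$, so that
$H^0(D,\OO_D(k))=H^0(F,\Sym^kT_F)$. A regular function on
$\widetilde\Sigma$ that vanishes to order $k$ along $F$ has a leading term
in this space. By (1), the field $\C(\widetilde\Sigma)$ is finite over the
field generated by the regular functions. Passing to residue fields for the
order of vanishing along $F$, we see that $\C(D)$ is finite over the field
of ratios of leading terms of equal order. Choose a transcendence basis of
the latter field, written with a common denominator. This gives sections of
some $\OO_D(k)$, $k>0$, that define a generically finite rational map. So
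$\OO_D(1)$ is big.

By Kodaira's lemma, $\Sym^kT_F\otimes\mathcal A^{-1}$ has a nonzero section
for some $k>0$ and some ample line bundle $\mathcal A$. Miyaoka's theorem
\cite{Mi} says that if $F$ is not uniruled, then $\Omega^1_F$ is nef on a
general complete intersection curve of large degree. The section would
vanish on all such curves. Hence $F$ is uniruled.
\end{enumerate}
The last assertion follows from Lemma \ref{Lup}.
\end{proof}

\subsection{Parabolic induction}\label{Sind}

Now let $X=\tau+\gamma$ be any semisimple element. Put $\mf a=\R\gamma$;
if $X$ is regular, we also allow $\mf a=\mf h\cap\mf p$. In both cases the
stabilizer $G_X$ centralizes $\mf a$. Let $\mf m$ be the centralizer of
$\mf a$ in $\mf g$. Let $M$ be the group generated by $G_X$ and the
connected subgroup with Lie algebra $\mf m$, and put $K_M=K\cap M$.

The orbit $\OO_M=M\cdot X$ is connected. It is the translate, by a central
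element of $\mf m$, of an elliptic orbit of $[\mf m,\mf m]$. We denote the
K\"ahler model of this orbit by $E'$, with projection $b:E'\to Z'$ and
potential $\varphi$, and identify $Z'$ with $K_M\cdot\tau$. The group $K_M$
is generated by its identity component and its stabilizer of $\tau$. By
Proposition \ref{Pmodel}, the identification $\OO_M\cong E'$ is therefore
$K_M$-equivariant.

\begin{prop}\label{Pind}\hfill
\begin{enumerate}
\item $w(\OO_X)\ge w(\OO_M)$.
\item If a dense open subset of $E'$ is covered by a family of complete
rational curves of area $a$, then $w(\OO_X)\le a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mf m\oplus\mf r$ be a real parabolic subalgebra with nilradical
$\mf r$, and put $R=\exp\mf r$ and $R^-=\theta(R)$. For $X'\in\OO_M$ the
operator $\ad X'$ is invertible on $\mf r$, so $R\cdot X'=X'+\mf r$. Since
$G_X\subset M$, we get
\[ \OO_X=G\times_{MR}(\OO_M+\mf r)=K\times_{K_M}(\OO_M+\mf r). \]
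The pullback of $\omega$ under the map $(g,W)\mapsto g\cdot W$, with
$W\in\OO_M+\mf r$, is
\begin{equation}\label{Eind}
\omega_{\OO_M}-d\ip{W}{g^{-1}dg}.
\end{equation}
To see this, write a tangent vector as $(g\xi,[\eta,W])$ with
$\xi\in\mf g$ and $\eta\in\mf m\oplus\mf r$, and expand
$\ip{W}{[\xi+\eta,\xi'+\eta']}$.

Restricting \eqref{Eind} to $g\in R^-$, we find an open subset of $\OO_X$
symplectomorphic to $\OO_M\times T^*R^-$. The second factor is a symplectic
vector space, so (1) follows.

For (2) we restrict to $g\in K$. Projection to $\mf k$ maps $\mf r$
isomorphically onto the orthogonal complement of $\mf k\cap\mf m$. So by
\eqref{Eind}, $\OO_X$ is the symplectic reduction at zero of
$(K\times\mf k)\times\OO_M$ by $K_M$. Here $K\times\mf k$ has the form
$-d\ip{\zeta}{k^{-1}dk}$, and $h\in K_M$ acts by
$(k,\zeta,X')\mapsto(kh^{-1},h\zeta,hX')$. The map
$(k,\zeta)\mapsto k\exp(i\zeta)$ identifies $K\times\mf k$ with $K_\C$, and
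turns its form into the K\"ahler form $dd^c\kappa$, where $\kappa$ is a
positive multiple of $|\zeta|^2$; compare \cite[\S1.2]{Bie}. We now put
this K\"ahler reduction into the shape required by Lemma \ref{Lup}.

Let $P=K\cdot\tau$, with its K\"ahler form $\omega_P$. It contains $Z'$ as
a K\"ahler submanifold. Choose equivariant holomorphic maps
$z\mapsto[v_j(z)]$ from $P$ to projectivized unitary representations of
$K$, and real numbers $c_j$, so that the inclusion $P\subset\mf k$ is the
linear combination, with coefficients $c_j$, of the corresponding moment
maps. This amounts to writing $\tau$ as a real combination of extremal
weights. On $K_\C\times P$ put
\[ \ell(g,z)=\sum_jc_j\log\frac{|gv_j(z)|^2}{|v_j(z)|^2}. \]
Then $\ell(gh,z)=\ell(g,hz)+\ell(h,z)$, and
$|\ell(k\exp i\zeta,z)|\le C|\zeta|$. Define $A:K_\C\times E'\to P$ by
$A(g,y)=g\cdot b(y)$. The product K\"ahler form on $K_\C\times E'$ equals
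\[ A^*\omega_P+dd^c\Psi,\qquad\text{where }\
\Psi(g,y)=\kappa(g)+\varphi(y)-\ell(g,b(y)). \]

The complexification $K_{M,\C}$ acts freely on $K_\C\times E'$, preserving
$A$, and
\[ \Psi(gh^{-1},hy)=\kappa(gh^{-1})+\varphi(hy)+\ell(h,b(y))-\ell(g,b(y)).
\]
The derivative of this expression at $h=1$, in the directions
$i(\mf k\cap\mf m)$, is a fixed nonzero multiple of a moment map for $K_M$.
It is the moment map used in the reduction: the two agree on $K\times Z'$,
where $d\kappa$ and $d\varphi$ vanish. So the zero level consists of the
critical points of $\Psi$ along the $K_{M,\C}$-orbits.

On each orbit $\Psi$ is $K_M$-invariant, and has positive second derivative
along the curves $\exp(it\xi)$, $0\ne\xi\in\mf k\cap\mf m$. It is also
proper and bounded below there, since $\kappa$ is quadratic in $\zeta$,
$\ell$ grows at most linearly, and $\varphi\ge0$. Hence its critical set on
each orbit is a single, transversally nondegenerate, $K_M$-orbit of minima.
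Thus the reduction is
\[ Y=K_\C\times_{K_{M,\C}}E', \]
and the minimum of $\Psi$ along the orbits is a smooth function $\psi$ on
$Y$. At points of the zero level, $d\Psi$ agrees with the pullback of
$d\psi$, and so the same holds for $d^c$. Restricting to the zero level and
differentiating, we find that the reduced K\"ahler form is
$A^*\omega_P+dd^c\psi$.

Finally, $[g,y]\mapsto(gK_{M,\C},\,g\cdot x(y),\,A(g,y))$ embeds $Y$ as a
closed subvariety of $K_\C/K_{M,\C}\times\mf p_\C\times P$, and the first
two factors are affine. The $K_\C$-translates of the given curves in $E'$
cover a dense open subset of $Y$ and have area $a$. Lemma \ref{Lup} now
gives (2).
\end{proof}

The main theorem follows by assembling these results.

\begin{proof}[Proof of Theorem \ref{T1}]\hfill
\begin{enumerate}
\item Take $\mf a=\mf h\cap\mf p$. Then $\mf h\cap[\mf m,\mf m]$ is a
Cartan subalgebra of $[\mf m,\mf m]$ contained in $\mf k$. Its roots are
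the imaginary roots, and none of them vanishes on $\tau$. So Proposition
\ref{Preg} applies to $\OO_M$. It provides both the lower bound for
$w(\OO_M)$ and the rational curves needed in Proposition \ref{Pind}.

\item Take $\mf a=\R\gamma$. The displayed equality of dimensions says that
$x$ is generically finite on $E'$. If it holds, the width is infinite by
Propositions \ref{Plow} and \ref{Pind}. If it fails, the width is finite by
Propositions \ref{Psing} and \ref{Pind}. For the last assertion, apply
Proposition \ref{Plow} to $\OO_M$ with $S=\Pi_\tau$, for which $\Phi_S$ is
an embedding, and use Proposition \ref{Pind} once more.
\end{enumerate}
\end{proof}

\section{Discrete series and examples}

Let $G'$ be a connected linear group with Lie algebra $\mf g$, and suppose
that it has a compact Cartan subgroup. The Harish-Chandra parameter of a
discrete series representation of $G'$ determines a regular elliptic orbit.
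By Vogan \cite[Theorem 6.2]{Vo} and Kostant \cite{Kos}, the representation
has a Whittaker model if and only if every simple root in the chamber of
its parameter is noncompact. Theorem \ref{T1} therefore has the following
consequence.

\begin{cor}\label{Cwhit}
A discrete series representation of $G'$ has a Whittaker model if and only
if its coadjoint orbit has infinite Gromov width. \qed
\end{cor}

To close, we work out the theorem for some classical groups.

\begin{remark}
Let $\mf g=\mf{su}(p,q)$, with $\ip{X}{X'}=-\operatorname{tr}(XX')$. A
regular elliptic element has eigenvalues $i\lambda_j$ with
$\lambda_1>\dots>\lambda_{p+q}$. Let $\epsilon_j=\pm$ be the sign of the
Hermitian form on the $j$th eigenline. Then
\[ w(\OO_X)=2\pi\min\{\lambda_j-\lambda_{j+1}:\epsilon_j=\epsilon_{j+1}\}.
\]
So the width is infinite exactly when the signs alternate. For $q=0$ this
is the known formula for flag manifolds. The patterns $++-$, $+-+$ and
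$-++$ give the three chambers of $SU(2,1)$ mentioned in the introduction.
\end{remark}

\begin{remark}
For $\mf{sl}_n(\R)$ and for complex Lie algebras there are no compact
imaginary roots, so all regular semisimple orbits have infinite width. For
$\mf{sl}_n(\mathbb H)$ the imaginary roots form $n$ orthogonal compact
pairs, so all regular semisimple orbits have finite width.
\end{remark}

\begin{remark}
Consider the singular orbit $SO_0(2n,1)/U(n)$, the twistor space of
hyperbolic $2n$-space. Here $\mf n\cap\mf p_\C$ is a maximal isotropic
subspace of $\C^{2n}$, and its $K_\C$-translates sweep out a variety of
dimension $2n-1$. Since $\dim\mf n=n(n+1)/2$, the width is infinite for
$n\le2$ and finite for $n\ge3$.
\end{remark}

Two questions are left open: the exact value of the finite widths of
singular semisimple orbits, and the widths of orbits that are neither
semisimple nor nilpotent. (Nilpotent orbits are cones, and have infinite
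width by scaling.)

\end{document}
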